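\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}{Corollary}[MainTheorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm}{\thistheoremname}
\newenvironment{namedthm}[1]{\renewcommand{\thistheoremname}{#1}\begin{genericthm}}{\end{genericthm}}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{remark*}{Remark}
\newtheorem{question}{Question}
\newtheorem*{definition*}{Definition}
\newtheorem*{setup}{Setup}
\newtheorem*{notation}{Notation}

\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}

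\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\height}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title[Finite subgroups and recognition of algebraic groups]{Finite subgroups and recognition of algebraic groups in finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite simple group of finite Morley rank is algebraic as soon as it has a definably dense subgroup that is pseudofinite or locally finite. This supplies the missing identification step in Hrushovski's approach to the Cherlin--Zilber conjecture, and it shows that the conjecture is equivalent to the pseudofiniteness of the fixed subgroups of generic automorphisms. The proof rests on a version of the Borel--Tits theorem in which the target is an arbitrary group of finite Morley rank.

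As an application, we extend the theorems of Jordan and of Larsen and Pink on finite linear groups to the finite subgroups of every group of finite Morley rank.
\end{abstract}

\maketitle

\section{Introduction}

Klein's list of the finite rotation groups of $3$-space is the first instance of a general principle: a finite subgroup of a group of bounded dimension is small unless it has an algebraic reason to be large. Jordan carried Klein's counting over to $\GL_n(\CC)$, where the only such reason is a large abelian normal subgroup (see \cite{Bre23}). Larsen and Pink \cite{LP11} treated arbitrary fields, where unipotent groups and groups of Lie type also appear. Recently, McEnerney and Wiscons \cite{MW24} freed Klein's theorem from linear algebra, with settings such as finite Morley rank in view, and they asked what can be done in higher dimensions \cite[Question~4]{MW24}.

We pursue this theme in finite Morley rank, letting the ambient group carry the dimension in place of a module. The principle then becomes a recognition problem, because the ambient group is itself unknown. The Cherlin--Zilber conjecture, open since the 1970s, predicts that an infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field. We show that finite subgroups force this conclusion whenever there are enough of them.

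Our groups may carry extra structure, and \emph{definable} means interpretable with parameters. We write $G^\circ$ for the connected component of $G$ and $\Rad(G)$ for its largest solvable normal subgroup. A simple group is called \emph{algebraic} if it is definably isomorphic to $\bH(K)$ for an adjoint Chevalley group $\bH$ and a definable algebraically closed field $K$. A group is \emph{pseudofinite} if, as a pure group, it is elementarily equivalent to an ultraproduct of finite groups.

\begin{definition*}
Let $G$ be a group of finite Morley rank and $\Gamma$ any subgroup. The \textbf{hull} $\ov\Gamma$ is the smallest definable subgroup containing $\Gamma$. We say that $\Gamma$ is \textbf{dense} in $G$ if $\ov\Gamma=G$.
\end{definition*}

\subsection{Results}

Our main theorem makes no assumption on involutions and no inductive assumption on the proper sections of $G$. Nor does it ask for any compatibility between the pseudofiniteness of the subgroup and the definable sets of $G$.

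\begin{MainTheorem}\label{thm.Main}
Let $G$ be a group of finite Morley rank with a dense subgroup that is pseudofinite or locally finite. Then $G^\circ/\Rad(G^\circ)$ is a direct product of finitely many simple algebraic groups. In particular, if $G$ is infinite and simple, then $G$ is algebraic.
\end{MainTheorem}

The case of a simple group that is itself locally finite is due to Thomas \cite{Tho83}. The pseudofinite case comes from an approach to the Cherlin--Zilber conjecture suggested by Hrushovski \cite{Hru02}. An automorphism $\alpha$ of $G$ is \emph{generic} if $(G,\alpha)$ is existentially closed among the elementary extensions of $G$ equipped with an automorphism. The \emph{Principal Conjecture}, formulated in \cite{Ugu13} after Hrushovski, asserts that the fixed subgroup of a generic automorphism of an infinite simple group of finite Morley rank is pseudofinite. The plan is to identify this fixed subgroup by finite group theory and then to recover $G$ from it.

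U\u{g}urlu \cite{Ugu13} showed that a dense pseudofinite fixed subgroup has a normal subgroup of Lie type. Later work concerned \emph{tight} automorphisms, those whose fixed points are dense in every invariant connected definable subgroup, and the stronger \emph{supertight} ones. Karhum\"aki and U\u{g}urlu \cite{KU20} recovered $G$ as $\PGL_2(K)$ when $G$ has Pr\"ufer $2$-rank $1$ and a supertight automorphism all of whose powers have pseudofinite fixed subgroups; see also \cite{Kar24}. Kowalski and U\u{g}urlu Kowalski \cite{KUK26} proved that generic automorphisms are supertight. The recovery of $G$ in general remained open, and Theorem~\ref{thm.Main} settles it.

\begin{MainCorollary}\label{cor.Principal}
An infinite simple group of finite Morley rank having a tight automorphism with pseudofinite fixed subgroup is algebraic. Hence the Principal Conjecture implies the Cherlin--Zilber conjecture.
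\end{MainCorollary}

For pure groups, the reverse implication is a known consequence of the model theory of difference fields (see \cite{CH99,Ugu13,KU20}). The two conjectures are therefore equivalent, as was hoped in \cite{KU20} and \cite[\S1]{KUK26}. We do not prove either of them.

The heart of Theorem~\ref{thm.Main} is a recognition result, which says that an \emph{abstract} subgroup of Lie type determines the shape of its hull. Groups of Lie type are reviewed in \S\ref{s.Lie}; they include the Steinberg, Suzuki, and Ree groups.

\begin{MainTheorem}\label{thm.Recognition}
Let $\Gamma\le\bH(E)$ be a simple group of Lie type over an infinite perfect field $E$. Suppose that $\Gamma$ is embedded as a dense subgroup in a group $G$ of finite Morley rank. Then the following hold.
\begin{enumerate}
\item\label{i.ring} There is a definable commutative ring $R\supseteq E$ such that the inclusion $\Gamma\to\bH(R)$ extends to a definable homomorphism $G\to\bH(R)$ with central kernel.
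\item\label{i.fields} Modulo a definable nilpotent normal subgroup, $G$ is definably isomorphic to $\bH(K_1)\times\dots\times\bH(K_m)$ for some definable algebraically closed fields $K_j\supseteq E$.
\end{enumerate}
\end{MainTheorem}

When $G$ is already known to be a simple algebraic group, this is a case of the theorem of Borel and Tits on abstract homomorphisms \cite{BT73}; for other algebraic targets, see \cite{Sei97,Rap11}. Their well-known example shows that rings cannot be avoided.

\begin{example}
Let $\partial$ be a nonzero derivation of $\CC$, and let $R=\CC[\varepsilon]/(\varepsilon^2)$. The map $a\mapsto a+\partial(a)\varepsilon$ embeds $\PGL_2(\CC)$ densely in $\PGL_2(R)$, a group with a $3$-dimensional abelian radical.
\end{example}

Our last theorem returns to Klein and Jordan. Write $\pi(G)$ for the set of primes $p$ such that $G$ has an infinite elementary abelian $p$-subgroup.

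\begin{MainTheorem}[Generalizing Jordan and Larsen--Pink]\label{thm.Jordan}
For every group $G$ of finite Morley rank there is an integer $J$ such that each finite subgroup $\Gamma\le G$ has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ satisfying the following:
\begin{enumerate}
\item $|\Gamma:\Gamma_1|\le J$;
\item $\Gamma_1/\Gamma_2$ is a direct product of finite simple groups of Lie type whose characteristics lie in $\pi(G)$;
\item $\Gamma_2/\Gamma_3$ is abelian;
\item $\Gamma_3$ is a nilpotent $\pi(G)$-group.
\end{enumerate}
In particular, if $\pi(G)$ is empty, then every finite subgroup of $G$ has an abelian normal subgroup of index at most $J$.
\end{MainTheorem}

Hrushovski and Wagner \cite{HW08} gave a model-theoretic form of the counting estimates of Larsen and Pink, and Borovik \cite{Bor24} applied theorems of Jordan type to modules of finite Morley rank. Coarser structure theorems hold for locally finite groups of finite centralizer dimension \cite{BK19,But18}. We also obtain a criterion for algebraicity that mentions only finite subgroups.

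\begin{MainCorollary}\label{cor.Finite}
An infinite simple group of finite Morley rank is algebraic of positive characteristic if and only if, for every definable family of proper subgroups, some finite subgroup lies in no member of the family.
\end{MainCorollary}

\begin{remark*}
Theorem~\ref{thm.Recognition} does not use the classification of the finite simple groups. The other results do, through Fact~\ref{fact.CFSG}.
\end{remark*}

\subsection{Questions}

Three problems seem natural at this point. The last concerns the rotation group itself, which lacks the unipotent elements that our method needs.

\begin{question}
Can Theorem~\ref{thm.Jordan} be proved without the classification of the finite simple groups, as its linear prototype was?
\end{question}

\begin{question}
For connected $G$, can the constant $J$ be bounded in terms of the rank of $G$ alone?
\end{question}

\begin{question}
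Is a simple group of finite Morley rank with a dense subgroup isomorphic to $\SO_3(\R)$ necessarily of the form $\PGL_2(K)$?
\end{question}

\section{Dense subgroups}\label{S.Dense}

Throughout this section, $G$ is a group of finite Morley rank. Our references for the general theory are \cite{BN94,Poi01}. We freely use the definability and additivity of the rank, Zilber's indecomposability theorem, and the fact that two definable subsets of full rank in a connected group must meet.

We also use the basic properties of hulls. If $A$ normalizes $B$, then $\ov A$ normalizes $\ov B$. If $A$ and $B$ normalize a definable subgroup $N\ge[A,B]$, then $[\ov A,\ov B]\le N$; in particular, the hull of an abelian or solvable group is abelian or solvable. Hulls commute with definable homomorphisms, and two definable homomorphisms that agree on $A$ agree on $\ov A$. The additive hull of a subring of a definable ring is a subring.

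\begin{fact}[see \cite{BN94,Poi01}]\label{fact.Basic}\leavevmode
\begin{enumerate}
\item\label{i.chains} For each definable family of subgroups of $G$, the chains of intersections of its members have bounded length. This applies in particular to chains of centralizers.
\item\label{i.finite} The finite members of a definable family of sets have bounded size.
\item $\Rad(G)$ exists and is definable. The derived subgroup of a connected solvable definable group is nilpotent.
\item\label{i.field} An infinite field of finite Morley rank is algebraically closed and has no proper infinite definable subring.
\item\label{i.inner} If $G$ is connected and $S$ is a definable normal subgroup that is simple algebraic, then $G=S\times C_G(S)$.
\item\label{i.simple} If $G$ is connected, or infinite and simple, then so is every elementary extension of $G$.
\end{enumerate}
\end{fact}

Call a subset of a group $\Gamma$ \textbf{syndetic} if finitely many of its left translates cover $\Gamma$. The next lemma passes from density with respect to subgroups to density with respect to sets. It is a familiar stabilizer argument (compare \cite{Wag90}).

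\begin{lemma}\label{lem.Density}
Let $\Gamma$ be dense in $G$. If a definable set $X\subseteq G$ contains a syndetic subset of $\Gamma$, then $\rk X=\rk G$.
\end{lemma}
\begin{proof}
Replacing $X$ by a finite union of translates, we may assume that $\Gamma\subseteq X$. We may then take $X$ of least rank, and of least degree for that rank, among the definable sets containing $\Gamma$. For $\gamma\in\Gamma$, the set $X\cap\gamma X$ contains $\Gamma$, so $\rk(X\mathbin{\triangle}\gamma X)<\rk X$. The elements $g\in G$ with $\rk(X\mathbin{\triangle}gX)<\rk X$ form a definable subgroup, which by density is $G$. Hence $\{(g,x)\in G\times X\mid gx\in X\}$ has rank $\rk G+\rk X$. The map $(g,x)\mapsto(x,gx)$ embeds this set in $X\times X$, so $\rk G\le\rk X$.
\end{proof}

\begin{lemma}\label{lem.Extension}
Let $\Gamma$ be an infinite simple group that is dense in $G$, and let $\psi\colon\Gamma\to H$ be a homomorphism to a definable group. If some definable partial map $\Phi$ from $G$ to $H$ agrees with $\psi$ on a syndetic subset of $\Gamma$, then $\psi$ extends to a definable homomorphism $G\to H$.
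\end{lemma}
\begin{proof}
Let $\Delta\le G\times H$ be the hull of the graph of $\psi$. It projects onto $G$, and it is connected because $\Gamma$ has no proper subgroup of finite index. By Lemma~\ref{lem.Density}, the intersection $X$ of $\Delta$ with the graph of $\Phi$ has full rank in $\Delta$. So if $(1,h)\in\Delta$, then $X$ meets $X\cdot(1,h)$. As $\Phi$ is a function, $h=1$. Thus $\Delta$ is the graph of the desired homomorphism.
\end{proof}

\begin{lemma}\label{lem.Persistence}
Let $\Gamma$ be dense in $G$. For each definable family of proper subgroups of $G$, some finite subset of $\Gamma$ lies in no member of the family. Consequently, $\Gamma$ is dense in every elementary extension of $G$.
\end{lemma}
\begin{proof}
For finite $X\subseteq\Gamma$, let $H(X)$ be the intersection of the members that contain $X$, with $H(X)=G$ if there are none. By Fact~\ref{fact.Basic}\eqref{i.chains}, we may choose $X$ with $H(X)$ maximal. Then $H(X\cup\{\gamma\})=H(X)$ for all $\gamma\in\Gamma$, so $\Gamma\le H(X)$. By density, no member contains $X$.

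For the second statement, apply the first to the family of all proper subgroups defined by instances of a given formula. That $X$ lies in none of them is a first-order property of $X$.
\end{proof}

\section{Recognition from a subgroup of Lie type}\label{S.Recognition}

Here we prove Theorem~\ref{thm.Recognition}. The algebraic input is collected in \S\ref{s.Lie}, and the plan is described in \S\ref{s.setup}. We construct the ring in \S\ref{s.ring} and the homomorphism in \S\ref{s.cell}, and we conclude in \S\ref{s.proof}.

\subsection{Groups of Lie type}\label{s.Lie}

Let $\bH$ be an adjoint Chevalley group scheme with irreducible root system, realized over $\Z$ as a closed subgroup of some $\GL_n$. Let $\bT$ be its standard maximal torus, and let $\bU$ and $\bV$ be the products of the positive and of the negative root subgroups. Multiplication identifies $\bV\times\bT\times\bU$ with an open subscheme of $\bH$, the \emph{big cell}. We use the customary notation $x_\alpha(a)$ and $h_\alpha(a)$.

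Let $E$ be an infinite perfect field. Following \cite[Chapters~12--13]{Car72}, let $\sigma$ be either the identity or one of the standard twisting automorphisms of $\langle\bU(E),\bV(E)\rangle$. It preserves $\bU(E)$, $\bV(E)$, and the diagonal subgroup. It acts by $\sigma(x_\alpha(a))=x_{\alpha'}(\pm\sigma_\alpha(a))$, where $\alpha\mapsto\alpha'$ is the permutation of the roots coming from a symmetry of the diagram and $\sigma_\alpha\in\Aut(E)$. There are two cases.
\begin{itemize}
\item \emph{Chevalley--Steinberg case.} All $\sigma_\alpha$ equal one automorphism, whose order ($1$, $2$, or $3$) is that of $\sigma$. We let $F$ be its fixed field.
\item \emph{Suzuki--Ree case.} The type is $B_2$ or $F_4$ in characteristic $p=2$, or $G_2$ in characteristic $p=3$. Here $\sigma^2=1$, the permutation exchanges short and long roots, and for short $\alpha$ we have $\sigma_\alpha=\theta$, where $\theta^2(a)=a^p$. We let $F=E$.
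\end{itemize}

\begin{definition*}
Let $U$ and $V$ be the groups of $\sigma$-fixed points in $\bU(E)$ and $\bV(E)$. The associated \textbf{simple group of Lie type} over $E$ is $\Gamma=\langle U,V\rangle\le\bH(E)$. We set $T=\Gamma\cap\bT(E)$ and $B=TU$.
\end{definition*}

The group $\Gamma$ is indeed simple, and it contains a representative $n_0$ of the longest element $w_0$ of the Weyl group (see \cite[Chapters~11, 13, 14]{Car72} or \cite[\S11]{Ste68}). In particular, $U$ and $V$ are conjugate in $\Gamma$.

\begin{lemma}\label{lem.Lie}\leavevmode
\begin{enumerate}
\item\label{i.cell} The elements of $\Gamma$ in the big cell are those of $VTU$.
\item\label{i.weights} For each root $\beta$, the set $\beta(T)$ is infinite, and the ring $\Z[\beta(T)]$ is a subfield over which $E$ has finite degree.
\item\label{i.Zariski} $\Gamma$ is Zariski dense in $\bH$, and it meets each nonempty Zariski open subset of $\bH$ in a syndetic set.
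\end{enumerate}
\end{lemma}
\begin{proof}
If $vtu\in\Gamma$ is in the big cell, then $v$ and $u$ are fixed by $\sigma$ because the decomposition is unique. This gives \eqref{i.cell}.

If a $\sigma$-fixed diagonal element $t$ is inverted by $w_0$, then $t$ normalizes $\Gamma$, so $t^2=(tn_0t^{-1})n_0^{-1}\in T$. In the Chevalley--Steinberg case, this applies to $t=\prod_{\alpha>0}h_\alpha(a)$ with $a\in F^\times$, and $\beta(t^2)=a^{4\height(\beta)}$. In the Suzuki--Ree case, $w_0=-1$, so
\begin{equation}\label{eq.torus}
h_\alpha(a)^2\,h_{\alpha'}(\theta(a))^2\in T\qquad\text{for $\alpha$ short and simple, and $a\in E^\times$.}
\end{equation}
For suitable $\alpha$, the value of $\beta$ on this element is $a^k\theta(a)^l$ with $(k,l)\ne(0,0)$. Taking $a=b^k\theta(b)^{-l}$ gives the value $b^{k^2-pl^2}$, and $k^2-pl^2\ne0$.

So in both cases $\beta(T)$ contains all $d$th powers from $F^\times$ for some $d>0$. As $F$ is perfect, we may take $d$ to be nonzero in $F$. Let $F'$ be the ring generated by these powers. It is an infinite field, since $s^{-1}=s^{d-1}(s^{-1})^d$. For $a\in F$, the polynomial $(y+a)^d$ maps $F'$ into $F'$, so by interpolation its coefficient $da$ lies in $F'$. Thus $F'=F$, and $F\subseteq\Z[\beta(T)]\subseteq E$. This gives \eqref{i.weights}.

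For Zariski density, it suffices to show that the Zariski closure of $U$ contains the simple root subgroups, the argument for $V$ being the same. In the Chevalley--Steinberg case, $U$ is the group of $F$-points of an $F$-form of $\bU$, so it is Zariski dense in $\bU$. In the Suzuki--Ree case, we just saw that $a^k\theta(a)^l$ is never identically $1$ for $(k,l)\neq(0,0)$, so \eqref{eq.torus} shows that $T$ is Zariski dense in $\bT$. The Zariski closure of $U$ is then normalized by $\bT$, so it is a product of root subgroups. Each simple root occurs in this product because the corresponding coordinate is not identically zero on $U$ \cite[\S13.6]{Car72}.

Finally, by Zariski density, the $\Gamma$-translates of a nonempty open set cover $\bH$, and finitely many of them suffice.
\end{proof}

\begin{lemma}\label{lem.DenseInH}
If $K\supseteq E$ is a field of finite Morley rank, then $\Gamma$ is dense in $\bH(K)$.
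\end{lemma}
\begin{proof}
Let $H$ be the hull of $\Gamma$. It is enough to find a full root subgroup $x_\alpha(K)$ in $H$. Indeed, its $\Gamma$-conjugates then generate a Zariski closed subgroup, which is normal in $\bH(K)$ by Lemma~\ref{lem.Lie}\eqref{i.Zariski} and so equals $\bH(K)$. Note that the additive hull of $F$ is $K$, by Fact~\ref{fact.Basic}\eqref{i.field}.

In the Chevalley--Steinberg case, let $\alpha$ be the highest root. Then $\alpha'=\alpha$, and $\Gamma$ contains $x_\alpha(cF)$ for some $c\in E^\times$. Hence $x_\alpha(K)\le H$.

In the Suzuki--Ree case, let $\alpha$ be the highest short root. Then $\alpha'$ is the highest root, and the two root subgroups commute. So $\Gamma$ contains $x_\alpha(a)x_{\alpha'}(\pm\theta(a))$ for all $a\in E$, with a fixed sign. Let $D\le K\times K$ be the additive hull of the graph of $\theta$. It is a subring that projects onto both factors, and $x_\alpha(a)x_{\alpha'}(\pm b)\in H$ for $(a,b)\in D$. If $D$ meets a coordinate axis nontrivially, then it contains that axis, and we are done. Otherwise $D$ is the graph of a definable automorphism of $K$. Its square agrees with the Frobenius map on $E$, hence on $K$ by Fact~\ref{fact.Basic}\eqref{i.field}. This is impossible, as the Frobenius map is not a square in $\Aut(\FF_{p^2})$.
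\end{proof}

\begin{notation}
For a root $\beta$, let $f_\beta$ be the regular function on the big cell given by $f_\beta(vtu)=\beta(t)$.
\end{notation}

The translates of this one function are enough to coordinatize $\bH$.

\begin{lemma}\label{lem.Coordinates}
Let $\beta$ be a root, and let $\mathcal F$ be the subfield of the function field $E(\bH)$ generated over $E$ by the functions $x\mapsto f_\beta(\gamma x\gamma')$ for $\gamma,\gamma'\in\Gamma$. Then $E(\bH)$ is purely inseparable over $\mathcal F$.
\end{lemma}
\begin{proof}
Write $f=f_\beta$. Let $\Omega$ be an algebraic closure of $E(\bH)$, and let $x\in\bH(\Omega)$ be the generic point. The fixed field of $\Aut(\Omega/\mathcal F)$ is the perfect closure of $\mathcal F$, so it suffices to show that every image $y$ of $x$ under this group equals $x$.

We have $f(\gamma x\gamma')=f(\gamma y\gamma')$ for all $\gamma,\gamma'\in\Gamma$. By Zariski density, $f(gxg')=f(gyg')$ for all $g,g'\in\bH(\Omega)$ at which both sides are defined. Putting $z=x^{-1}y$ and $h=gxg'$, this reads $f(h)=f(h\,g'^{-1}zg')$. So all conjugates of $z$ lie in the stabilizer of the rational function $f$ under right translation. This stabilizer is proper because $f$ is not constant. Since $\bH(\Omega)$ is simple, $z=1$.
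\end{proof}

\subsection{Setup and strategy}\label{s.setup}

The following is in force until the end of the section.

\begin{setup}
Let $\Gamma\le\bH(E)$ be as in \S\ref{s.Lie}, and let $G$ be a group of finite Morley rank in which $\Gamma$ is dense. Note that $G$ is connected. Bars denote hulls in $G$, so $\ov B=\ov T\,\ov U$.

List the positive roots as $\beta_1,\dots,\beta_r$ in order of nondecreasing height. Let $\bU_i$ be the product of the root subgroups for $\beta_i,\dots,\beta_r$, with $\bU_{r+1}=1$. The $\beta_i$-coordinate $c_i$ is a homomorphism from $\bU_i$ to the additive group, with kernel $\bU_{i+1}$. Set
\[U_i=U\cap\bU_i(E),\qquad A_i=c_i(U_i),\qquad F_i=\Z[\beta_i(T)],\qquad M_i=\ov{U_i}/\ov{U_{i+1}}.\]
Define $V_i\le V$ in the same way using the roots $-\beta_i$.
\end{setup}

Nothing is known in advance about centralizers, involutions, or Borel subgroups of $G$, and we will not try to determine them. Instead, the action of $\ov T$ on $M_i$ provides a definable ring containing $E$. The main point is that $f_{\beta_i}$ is then the restriction to $\Gamma$ of a definable function with values in this ring. By Lemma~\ref{lem.Coordinates}, the matrix entries of $\gamma\in\Gamma$ are computed by a definable function of $\gamma$ on a syndetic set, and Lemma~\ref{lem.Extension} turns this into a representation of $G$.

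\subsection{The rings}\label{s.ring}

The group $A_i\le E$ is a vector space of finite dimension over the field $F_i$. The group $M_i$ is abelian and is centralized by $\ov U$, since $[U,U_i]\le U_{i+1}$; we write it additively. The isomorphism $A_i\cong U_i/U_{i+1}$ induces a $T$-equivariant map $\iota_i\colon A_i\to M_i$ with dense image.

Each element of the group ring $\Z[T]$ acts on $M_i$ as a definable endomorphism. If it maps to $0$ in $F_i$, then it kills $\iota_i(A_i)$ and hence $M_i$. Therefore \emph{$M_i$ is an $F_i$-vector space on which $t\in T$ acts as the scalar $\beta_i(t)$}, and $\iota_i$ is linear. Likewise, $\ov{V_i}/\ov{V_{i+1}}$ is an $F_i$-vector space on which $t$ acts as $\beta_i(t)^{-1}$.

The next construction follows the proof of Zilber's field theorem. For algebraic targets, the idea of making the closure of a root subgroup into a ring appears in \cite{KS09,Rap11}.

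\begin{lemma}\label{lem.Ring}
Suppose that $M_i\ne0$, and let $S_i$ be the subring of $\End(M_i)$ generated by $\ov T$. Then $S_i$ is a commutative $F_i$-algebra, and both $S_i$ and its action on $M_i$ are definable. The ring
\[R_i=S_i\otimes_{F_i}E\]
is also definable, and if $E$ has characteristic $p>0$, then $a\mapsto a^p$ is bijective on $R_i$.
\end{lemma}
\begin{proof}
As $\ov T$ is abelian, $S_i$ is commutative, and it contains $F_i$. Let $a_1,\dots,a_k$ be an $F_i$-basis of $A_i$, and set $m=(\iota_i(a_1),\dots,\iota_i(a_k))\in M_i^k$. The kernel of an element of $S_i$ is a definable subspace of $M_i$, so by density the map $s\mapsto sm$ is injective on $S_i$.

The elements $st-s$ with $s\in\ov T$ and $t\in\ov T^\circ$ additively generate an ideal of $S_i$. Since $\beta_i(T)$ is infinite, some $t\in T\cap\ov T^\circ$ has $\beta_i(t)\ne1$, and then $t-1$ is a unit. So this ideal is $S_i$. Thus $S_im$ is generated by the sets $\ov T^\circ sm-sm$ for $s\in\ov T$, which are indecomposable and contain $0$. By Zilber's indecomposability theorem, there is $\ell$ such that every element of $S_i$ is a sum of $\ell$ differences of elements of $\ov T$. This presents $S_i$ as a definable quotient of $\ov T^{2\ell}$ acting definably on $M_i$, so its ring operations are definable too.

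The additive hull of $F_i$ in $S_i$ is a definable subring. Its group of units contains the image of $T$, hence that of $\ov T$, so $F_i$ is additively dense in $S_i$. An $F_i$-basis of $E$ identifies $R_i$ with a finite power of $S_i$. Thus $R_i$ is definable, and $E$ is additively dense in it.

In characteristic $p$, the image of $a\mapsto a^p$ is a definable additive subgroup containing the perfect field $E$, so the map is onto. Its kernel is then finite, and being an $E$-subspace, it is $0$.
\end{proof}

\subsection{The big cell}\label{s.cell}

The following lemma allows us to define functions on $\ov V\,\ov B$.

\begin{lemma}\label{lem.WellDefined}
Every homomorphism $\chi$ from $\ov B$ to an abelian group is trivial on $\ov V\cap\ov B$.
\end{lemma}
\begin{proof}
Set $Y_j=\ov{V_j}\cap\ov B$, so that $Y_{r+1}=1$. We assume that $\chi$ is trivial on $Y_{j+1}$ and show that it is trivial on $Y_j$.

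Consider the surjection $\Z[T]\to F_j$ given by $t\mapsto\beta_j(t)^{-1}$. The augmentation ideal maps onto a nonzero ideal of the field $F_j$, so it contains an element $e$ that maps to $1$. Then $e$ acts as the identity on $\ov{V_j}/\ov{V_{j+1}}$, and so also on the $T$-submodule $Y_j/Y_{j+1}$. On the other hand, $T\le\ov B$, so $\chi$ is invariant under conjugation by $T$. The map induced by $\chi$ on $Y_j/Y_{j+1}$ therefore kills the image of $e$, which is everything.
\end{proof}

\begin{proposition}\label{prop.Representation}
Suppose that $M_i\ne0$. Then the inclusion $\Gamma\to\bH(R_i)$ extends to a definable homomorphism $\Psi_i\colon G\to\bH(R_i)$, and $\ov{U_i}\cap\ker\Psi_i\le\ov{U_{i+1}}$.
\end{proposition}
\begin{proof}
Write $\beta=\beta_i$ and $f=f_\beta$. The action on $M_i$ gives a definable homomorphism $\chi\colon\ov B\to S_i^\times\le R_i^\times$ with $\chi(tu)=\beta(t)$ for $t\in T$ and $u\in U$.

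\begin{claim}\label{cl.f}
There is a definable function $\tilde f\colon\ov V\,\ov B\to R_i$ such that $\tilde f(\gamma)=f(\gamma)$ for every $\gamma\in\Gamma$ in the big cell.
\end{claim}
\begin{proofclaim}
Set $\tilde f(vb)=\chi(b)$ for $v\in\ov V$ and $b\in\ov B$. If $vb=v'b'$, then $b'b^{-1}\in\ov V\cap\ov B$, so $\tilde f$ is well defined by Lemma~\ref{lem.WellDefined}. Now use Lemma~\ref{lem.Lie}\eqref{i.cell}.
\end{proofclaim}

\begin{claim}
The homomorphism $\Psi_i$ exists.
\end{claim}
\begin{proofclaim}
By Lemma~\ref{lem.Coordinates}, the matrix entries $x_{ab}$ satisfy identities of rational functions
\begin{equation}\label{eq.entries}
x_{ab}^{\,q}=\frac{P_{ab}\bigl(f(\gamma_1x\gamma_1'),\dots,f(\gamma_sx\gamma_s')\bigr)}{Q\bigl(f(\gamma_1x\gamma_1'),\dots,f(\gamma_sx\gamma_s')\bigr)}.
\end{equation}
Here $\gamma_j,\gamma_j'\in\Gamma$, the $P_{ab}$ and $Q$ are polynomials over $E$, and $q$ is a power of the characteristic, with $q=1$ in characteristic $0$. These identities hold at each point of the nonempty open set $\mathcal O\subseteq\bH$ where all $\gamma_jx\gamma_j'$ lie in the big cell and the denominator is nonzero.

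Now let $x$ range over $G$. Evaluate the right side of \eqref{eq.entries} in $R_i$, with $\tilde f$ in place of $f$, and take the unique $q$th root provided by Lemma~\ref{lem.Ring}. Let $\Phi(x)$ be the resulting matrix whenever all terms are defined, the denominator is a unit, and the matrix lies in $\bH(R_i)$. Only finitely many parameters are involved, so $\Phi$ is a definable partial map. By Claim~\ref{cl.f}, it agrees with the inclusion $\Gamma\to\bH(R_i)$ on $\Gamma\cap\mathcal O$. This set is syndetic by Lemma~\ref{lem.Lie}\eqref{i.Zariski}, so Lemma~\ref{lem.Extension} applies.
\end{proofclaim}

\begin{claim}
$\ov{U_i}\cap\ker\Psi_i\le\ov{U_{i+1}}$.
\end{claim}
\begin{proofclaim}
By density, $\Psi_i$ maps $\ov T$ into $\bT(R_i)$ and each $\ov{U_j}$ into $\bU_j(R_i)$. So $c_i\circ\Psi_i$ induces a homomorphism $c\colon M_i\to R_i$, and it suffices to show that $c$ is injective. The maps $\beta\circ\Psi_i$ and $\chi$ agree on $T$, hence on $\ov T$, which implies that $c$ is $S_i$-linear.

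Let $a_1,\dots,a_k$ be an $F_i$-basis of $A_i$. The subgroup $\sum_jS_i\,\iota_i(a_j)$ is definable and contains $\iota_i(A_i)$, so it equals $M_i$. But $c(\iota_i(a_j))=a_j$, and the $a_j$ are linearly independent over $S_i$ in $S_i\otimes_{F_i}E$. Hence $c$ is injective.
\end{proofclaim}
This proves the proposition.
\end{proof}\setcounter{claim}{0}

\subsection{Proof of Theorem~\ref{thm.Recognition}}\label{s.proof}

It remains to combine the maps $\Psi_i$.

\begin{proof}[Proof of Theorem~\ref{thm.Recognition}]
Since $U\ne1$, some $M_i$ is nonzero. Let $R$ be the product of the rings $R_i$ for which $M_i\ne0$, and let $\Psi\colon G\to\bH(R)$ be the product of the corresponding maps $\Psi_i$. Set $Z=\ker\Psi$.

\begin{claim}
$Z$ is central in $G$.
\end{claim}
\begin{proofclaim}
By Proposition~\ref{prop.Representation}, $Z\cap\ov U=1$, and by conjugacy, $Z\cap\ov V=1$. Since $\ov T$ normalizes $\ov U$ and $\ov V$, the group $Z\cap\ov T$ centralizes both. Thus it centralizes $\Gamma$, and hence $G$.

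The set $X=\ov V\,\ov T\,\ov U$ has full rank in $G$ by Lemmas~\ref{lem.Lie} and~\ref{lem.Density}. So for $z\in Z$, the sets $Xz$ and $X$ meet, say $vtuz=v't'u'$. Apply $\Psi$. Uniqueness of the decomposition in $\bV(R)\bT(R)\bU(R)$ gives $\Psi(v)=\Psi(v')$ and $\Psi(u)=\Psi(u')$, whence $v=v'$ and $u=u'$. Then $uzu^{-1}=t^{-1}t'$ lies in $Z\cap\ov T$, so $z$ is central.
\end{proofclaim}

This proves \eqref{i.ring}. For \eqref{i.fields}, note that the finitely generated ideals of $R$ are definable vector spaces over the infinite field $E$, so a proper inclusion between two of them increases the rank. Thus $R$ has finite length, and all of its ideals are definable. Its nilradical $I$ is nilpotent, and $R/I$ is a finite product of definable fields $K_j\supseteq E$, each algebraically closed by Fact~\ref{fact.Basic}\eqref{i.field}.

The kernel of $\bH(R)\to\prod_j\bH(K_j)$ consists of matrices congruent to $1$ modulo $I$, so it is nilpotent. As $Z$ is central, the kernel $N$ of $G\to\prod_j\bH(K_j)$ is nilpotent as well. By Lemma~\ref{lem.DenseInH}, $G$ maps onto each $\bH(K_j)$. So $G/N$ is a subdirect product of finitely many nonabelian simple groups, and it therefore projects isomorphically onto the product of some of them.
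\end{proof}\setcounter{claim}{0}

\section{Hulls of pseudofinite and locally finite groups}\label{S.Hulls}

We turn to Theorem~\ref{thm.Main}. The passage to the socle below is in the spirit of \cite{Wil95,Ugu13}. We need two consequences of the classification of the finite simple groups.

\begin{fact}\label{fact.CFSG}\leavevmode
\begin{enumerate}
\item\label{i.Point} Let $S$ be an infinite ultraproduct of nonabelian finite simple groups. If the chains of centralizers in $S$ have bounded length, then $S$ is a simple group of Lie type over an infinite perfect field.
\item\label{i.Schreier} The outer automorphism groups of the finite simple groups are solvable of bounded derived length.
\end{enumerate}
\end{fact}

To see \eqref{i.Point}, note that a direct product of $k$ nonabelian groups has a chain of centralizers of length $k$. The hypothesis thus excludes alternating groups of unbounded degree and classical groups of unbounded rank. So almost all factors have the same Lie type, and by Point's theorem \cite{Poi99}, $S$ is the group of that type over the ultraproduct of the underlying finite fields.

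\begin{proof}[Proof of Theorem~\ref{thm.Main}]
Let $\Gamma$ be the given dense subgroup of $G$.

\begin{claim}
We may assume that $\Rad(G)=1$.
\end{claim}
\begin{proofclaim}
Since $\Rad(G^\circ)=G^\circ\cap\Rad(G)$, we need only check that the hypothesis passes to $G/\Rad(G)$. This is clear if $\Gamma$ is locally finite. If $\Gamma$ is pseudofinite, it suffices to show that $\Gamma\cap\Rad(G)$ is definable without parameters in the pure group $\Gamma$.

Let $d$ be the derived length of $\Rad(G)$. The hull of a solvable normal subgroup of $\Gamma$ is solvable and normal in $G$. So $\gamma\in\Gamma$ lies in $\Rad(G)$ exactly when its $\Gamma$-conjugates generate a solvable group of derived length at most $d$. This happens exactly when the $d$th derived word vanishes on all $2^d$-tuples of $\Gamma$-conjugates of $\gamma$, which is a first-order condition.
\end{proofclaim}

\begin{claim}
We may also assume that $\Gamma$ is an ultraproduct of finite groups.
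\end{claim}
\begin{proofclaim}
If $\Gamma$ is pseudofinite, then by the Keisler--Shelah theorem, some ultrapower of $\Gamma$ is isomorphic to an ultraproduct of finite groups. If $\Gamma$ is locally finite, form the ultraproduct of its finite subgroups along an ultrafilter for which each element of $\Gamma$ lies in almost all of them. Either way, we obtain an ultraproduct of finite groups lying between $\Gamma$ and an ultrapower $G^*$ of $G$. It is dense in $G^*$ by Lemma~\ref{lem.Persistence}.

A group has no nontrivial solvable normal subgroup exactly when no nontrivial element commutes with all of its conjugates, so $\Rad(G^*)=1$. Moreover, $(G^*)^\circ$ is the ultrapower of $G^\circ$. Finally, it is a first-order condition on parameters that given formulas define infinite fields $K_j$ and an isomorphism from $G^\circ$ onto $\prod_j\bH_j(K_j)$; this uses Fact~\ref{fact.Basic}\eqref{i.finite}. So the conclusion for $G^*$ implies the conclusion for $G$.
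\end{proofclaim}

Write $\Gamma$ as an ultraproduct of finite groups $\Gamma_i$. It has no nontrivial abelian normal subgroup, so neither do almost all $\Gamma_i$. The socle of such a $\Gamma_i$ is a direct product of nonabelian simple groups and has trivial centralizer. The number of simple factors is bounded for almost all $i$, by Fact~\ref{fact.Basic}\eqref{i.chains}. Hence the ultraproduct of the socles is a normal subgroup
\[S=S_1\times\dots\times S_k\]
of $\Gamma$, where each $S_j$ is an ultraproduct of nonabelian finite simple groups. The subgroup $\Lambda$ of $\Gamma$ that normalizes every $S_j$ has finite index, so $G^\circ\le\ov\Lambda$. By Fact~\ref{fact.CFSG}\eqref{i.Schreier}, $\Lambda/S$ is solvable, and hence so is $\ov\Lambda/\ov S$.

Suppose that $S_j$ is infinite. By Fact~\ref{fact.CFSG}\eqref{i.Point}, it is simple of Lie type over an infinite perfect field. Its hull is a connected normal subgroup of $G^\circ$, so $\Rad(\ov{S_j})\le\Rad(G^\circ)=1$. By Theorem~\ref{thm.Recognition}, $\ov{S_j}$ is a finite direct product of simple algebraic groups.

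Let $P$ be the product of the hulls of the infinite $S_j$. These hulls commute with one another and are centerless, so $P$ too is a finite direct product of simple algebraic groups. The connected group $G^\circ$ normalizes each simple factor, so Fact~\ref{fact.Basic}\eqref{i.inner} gives $G^\circ=P\times C$ with $C=C_{G^\circ}(P)$. Since $P$ has finite index in $\ov S$, the group $C\cap\ov S$ is finite and normal in $G^\circ$. It is therefore central, and so trivial. Thus $C$ embeds in $\ov\Lambda/\ov S$ and is solvable. We conclude that $C\le\Rad(G^\circ)=1$ and $G^\circ=P$.
\end{proof}\setcounter{claim}{0}

\section{Structure of the finite subgroups}\label{S.Jordan}

To prove Theorem~\ref{thm.Jordan}, we apply Theorem~\ref{thm.Main} to an ultraproduct of counterexamples. The linear theorem then handles the semisimple quotient of the hull, and most of the work concerns the radical.

\subsection{Three facts}

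\begin{fact}[{\cite[Theorem~0.2]{LP11}}]\label{fact.LP}
Let $K$ be a field. A finite subgroup of $\GL_n(K)$ with no nontrivial abelian normal subgroup has a normal subgroup, of index bounded in terms of $n$, that is a direct product of simple groups of Lie type in the characteristic of $K$. In characteristic $0$, the product is empty.
\end{fact}

\begin{fact}[{see \cite[Theorem~3.8]{Poi01} and \cite[\S9.1]{BN94}}]\label{fact.Scalar}
Let a connected group $L$ act definably and faithfully on an infinite abelian group $W$, all of finite Morley rank. If $W$ has no proper infinite definable $L$-invariant subgroup, then every connected definable abelian normal subgroup of $L$ is central.
\end{fact}

\begin{fact}[{\cite[Theorem~3]{BC09}}]\label{fact.Torality}
If $H$ is a connected group of finite Morley rank and $p\notin\pi(H)$, then every $p$-element of $H$ lies in a divisible abelian $p$-subgroup of $H$.
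\end{fact}

The $p$-elements of a definable quotient lift to $p$-elements. So Fact~\ref{fact.Torality} implies that $p\in\pi(G)$ whenever some definable section of $G$ is an infinite elementary abelian $p$-group.

\subsection{Proof of Theorem~\ref{thm.Jordan}}

Write $\pi=\pi(G)$. We will twice use the following observation: \emph{if $m$ is a $\pi'$-number, then a nilpotent subgroup of $G$ has only finitely many elements of order dividing $m$.} Indeed, these elements generate a nilpotent group whose exponent divides a power of $m$. Were it infinite, it would contain an infinite elementary abelian $p$-group for some $p$ dividing $m$.

\begin{proof}[Proof of Theorem~\ref{thm.Jordan}]
Suppose that for each positive integer $i$, there is a finite subgroup $\Lambda_i\le G$ for which the conclusion fails with $J=i$. Let $\Lambda$ be a nonprincipal ultraproduct of the $\Lambda_i$, viewed in the corresponding ultrapower of $G$. Set
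\[L=\ov\Lambda^{\,\circ},\qquad R=\Rad(L),\qquad N=[L,R].\]
These groups are definable and normalized by $\Lambda$. By Theorem~\ref{thm.Main}, $L/R$ is definably isomorphic to a finite product $\prod_j\bH_j(K_j)$.

\begin{claim}
$N$ is nilpotent.
\end{claim}
\begin{proofclaim}
The group $(R^\circ)'$ is nilpotent. Take the series consisting of $R^\circ$ and the lower central series of $(R^\circ)'$, and refine it to a maximal series of connected definable normal subgroups of $L$ inside $R^\circ$. Each factor $W$ is abelian and is centralized by $(R^\circ)'$. By Fact~\ref{fact.Scalar}, the image of $R^\circ$ in $L/C_L(W)$ is central. So $[L,R^\circ]$ centralizes every factor, and it is nilpotent.

We show that $N=[L,R^\circ]$, working modulo $[L,R^\circ]$. Then $R^\circ$ is central, and $[L,R]\le R^\circ$ because $L$ is connected. So for $y\in R$, the map $x\mapsto[x,y]$ is a homomorphism from $L$ to an abelian group, and it is trivial on $L'R^\circ$. As $L/R$ is perfect, the definable subgroup $L'R^\circ$ has finite index in $L$, so it equals $L$.
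\end{proofclaim}

Write $L$, $R$, $N$, and $K_j$ as ultraproducts of uniformly definable objects $L_i$, $R_i$, $N_i$, and $K_{ij}$ of $G$. From now on, every assertion is made for almost all $i$, and \emph{bounded} means bounded independently of $i$. By \L o\'s's theorem, $L_i$, $R_i$, and $N_i$ are normalized by $\Lambda_i$, the group $R_i$ is solvable, $N_i$ is nilpotent, and $[L_i,R_i]\le N_i\le R_i$. Also, the fields $K_{ij}$ are infinite, and $L_i/R_i$ is definably isomorphic to $\prod_j\bH_j(K_{ij})$.

Set $D_i=\Lambda_i\cap L_i$ and $Q_i=\Lambda_i\cap R_i$. The index $|\Lambda_i:D_i|$ is bounded.

\begin{claim}\label{cl.top}
There is a normal subgroup $P_i$ of $\Lambda_i$, of bounded index and with $Q_i\le P_i\le D_i$, such that $P_i/Q_i$ is a direct product of simple groups of Lie type with characteristics in $\pi$.
\end{claim}
\begin{proofclaim}
The group $\Lambda\cap L$ is dense in $L$, so its image in the simple group $\bH_j(K_j)$ has no nontrivial abelian normal subgroup. The same then holds for the image $D_{ij}$ of $D_i$ in $\bH_j(K_{ij})$. Let $E_{ij}$ be the normal subgroup of $D_{ij}$ given by Fact~\ref{fact.LP}. If $K_{ij}$ has positive characteristic, then that characteristic lies in $\pi$, by the remark after Fact~\ref{fact.Torality}.

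The intersection of $D_i/Q_i$ with $\prod_jE_{ij}$ is normal of bounded index in $D_i/Q_i$. Its projection to $E_{ij}$ is normal, so is a product of simple factors of $E_{ij}$. The intersection is therefore a subdirect product, and hence a direct product, of simple groups of the required kind. Now let $P_i/Q_i$ be the product of all minimal normal subgroups of $D_i/Q_i$ that are direct products of such simple groups. It contains the intersection and is characteristic in $D_i/Q_i$.
\end{proofclaim}

Write the finite nilpotent group $\Lambda_i\cap N_i$ as $O_i\times Z_i$, where $O_i$ is a $\pi$-group and $Z_i$ is a $\pi'$-group.

\begin{claim}\label{cl.central}
$Z_i$ is central in $L_i$.
\end{claim}
\begin{proofclaim}
By the observation preceding the proof, applied to $N_i$, each element of $Z_i$ has a finite conjugacy class in $L_i$. By Fact~\ref{fact.Basic}\eqref{i.finite}, the finite classes of the groups $L_i$ have size at most some fixed $b$. In the connected group $L$, every element with at most $b$ conjugates is central, so the same is true in $L_i$.
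\end{proofclaim}

Since $[Q_i,P_i]\le O_i\times Z_i$, Claim~\ref{cl.central} gives $[Q_i,P_i,P_i]\le O_i$. In particular, $Q_i/O_i$ is nilpotent, and its derived subgroup is a $\pi'$-group. By the three subgroups lemma, $P_i'$ centralizes $Q_i/O_i$. Define $C_i$ by $C_i/O_i=Z(Q_i/O_i)$.

\begin{claim}\label{cl.abelian}
The index $|Q_i:C_i|$ is bounded.
\end{claim}
\begin{proofclaim}
Let $X$ be a Hall $\pi'$-subgroup of $Q_i$. Then $Q_i/O_i$ is the direct product of an abelian $\pi$-group and a copy of $X$, so we must bound $|X:Z(X)|$. Note that $X'\le Z_i\le Z(L_i)$.

For $x\in X$, let $I_x$ be the set of $z\in Z(L_i)$ such that $xz$ is conjugate to $x$ in $L_i$. The order of each such $z$ divides that of $x$, so $I_x$ is finite by our observation. The sets $I_x$ belong to a single definable family, so their sizes are at most some fixed $b'$. The $X$-conjugates of $x$ lie in $xI_x$, whence $|X:C_X(x)|\le b'$. By Fact~\ref{fact.Basic}\eqref{i.chains}, $Z(X)$ is the intersection of a bounded number of the groups $C_X(x)$.
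\end{proofclaim}

Consider the normal subgroups $O_i\le C_i\le P_i'C_i$ of $\Lambda_i$. The first is a nilpotent $\pi$-group, and $C_i/O_i$ is abelian. We have $P_i'\cap Q_i\le C_i$ because $P_i'$ centralizes $Q_i/O_i$, and $P_i'Q_i=P_i$ because $P_i/Q_i$ is perfect. Hence
\[P_i'C_i/C_i\cong P_i/Q_i\qquad\text{and}\qquad|\Lambda_i:P_i'C_i|=|\Lambda_i:P_i|\cdot|Q_i:C_i|.\]
By Claims~\ref{cl.top} and~\ref{cl.abelian}, almost all $\Lambda_i$ satisfy the conclusion of the theorem with one and the same constant. This contradicts their choice.
\end{proof}\setcounter{claim}{0}

\section{The corollaries}\label{S.Corollaries}

Both proofs use that an infinite simple group of finite Morley rank is algebraic if one of its elementary extensions is, as we saw in the proof of Theorem~\ref{thm.Main}.

\subsection{Proof of Corollary~\ref{cor.Principal}}

\begin{namedthm}{Corollary~\ref{cor.Principal}}
An infinite simple group of finite Morley rank having a tight automorphism with pseudofinite fixed subgroup is algebraic. Hence the Principal Conjecture implies the Cherlin--Zilber conjecture.
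\end{namedthm}

\begin{proof}
An infinite simple group is connected, so the fixed subgroup of a tight automorphism is dense, and Theorem~\ref{thm.Main} applies.

Now assume the Principal Conjecture, and let $G$ be an infinite simple group of finite Morley rank. Some elementary extension $G^*$ has a generic automorphism \cite[Lemma~2.2]{KUK26}, and generic automorphisms of stable groups are tight \cite[Theorem~3.8]{KUK26}. By Fact~\ref{fact.Basic}\eqref{i.simple}, $G^*$ is simple, so the fixed subgroup is pseudofinite. Thus $G^*$ is algebraic, and so is $G$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor.Finite}}

\begin{namedthm}{Corollary~\ref{cor.Finite}}
An infinite simple group of finite Morley rank is algebraic of positive characteristic if and only if, for every definable family of proper subgroups, some finite subgroup lies in no member of the family.
\end{namedthm}

\begin{proof}
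Suppose that $G=\bH(K)$ with $K$ of characteristic $p>0$, and let $E$ be the algebraic closure of $\FF_p$ in $K$. The group $\bH(E)$ is locally finite, and it is dense by Lemma~\ref{lem.DenseInH}. Given a family, the finite subset of $\bH(E)$ provided by Lemma~\ref{lem.Persistence} generates the required subgroup.

Conversely, for each definable family $\mathcal H$ of proper subgroups of $G$, choose a finite subgroup $\Gamma_{\mathcal H}$ lying in no member. The families are directed by inclusion, so there is an ultrafilter on them containing $\{\mathcal H\mid\mathcal H\supseteq\mathcal H_0\}$ for every $\mathcal H_0$. Let $\Gamma\le G^*$ be the resulting ultraproduct of the $\Gamma_{\mathcal H}$. Each proper definable subgroup of $G^*$ is an ultraproduct of members of a single family $\mathcal H_0$, so it does not contain $\Gamma$. By Theorem~\ref{thm.Main}, $G^*$ is algebraic, and so is $G$.

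If the characteristic were $0$, then $\pi(G)$ would be empty, and Theorem~\ref{thm.Jordan} would give $\Gamma$ an abelian subgroup of finite index. The same would hold for its hull $G^*$, which is infinite and simple, a contradiction.
\end{proof}

\end{document}
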